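\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem*{theoremc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\torus}{\mathbb{T}^2}
\newcommand{\fine}{C^{\dagger}(\torus)}
\newcommand{\Diff}{\mathrm{Diff}^{\infty}_0(\torus)}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\size}{\operatorname{size}}
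\newcommand{\inv}{^{-1}}
\newcommand{\norm}[1]{\|#1\|}

\title{Torus homeomorphisms with positive stable commutator length and their axes in the fine curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which torus homeomorphisms isotopic to the identity have positive stable commutator length. They are those whose rotation set has non-empty interior and whose essential factor has no non-zero power conjugate to its inverse. The same criterion holds in the group of smooth diffeomorphisms. We also show that every homogeneous quasi-morphism agrees, on any given finite set, with one built from the fine curve graph. Both results follow from a rigidity theorem: the axis of a hyperbolic isometry determines its essential factor up to conjugacy and powers.
\end{abstract}

\section{Introduction}
Bowden, Hensel and Webb \cite{BHW} defined the fine curve graph in order to construct quasi-morphisms on groups of surface homeomorphisms. They proved that it is Gromov hyperbolic. They deduced that, in positive genus, some maps isotopic to the identity have powers that cannot be written with a bounded number of commutators. This article is about the torus $\torus=\R^2/\Z^2$, and $G$ denotes the group of its homeomorphisms isotopic to the identity.

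\begin{definition}
A \emph{curve} is a non-contractible simple closed curve in $\torus$. The \emph{fine curve graph} $\fine$ has the curves as vertices. Two curves are adjacent when they have at most one point in common.
\end{definition}

The action of an element of $G$ on $\fine$ is hyperbolic exactly when its rotation set has non-empty interior \cite{BHMMW}. Guih\'eneuf and Militon \cite{GM} described the elliptic and parabolic elements, and Einabadi \cite{Ein} showed that a generic diffeomorphism of the Anosov-Katok class is parabolic and non-proper. We return to the question for which the graph was made: which elements of $G$ are detected by a quasi-morphism? By Bavard duality these are the elements with positive \emph{stable commutator length}
\[
\scl(f)=\lim_{n\to\infty}\frac{\mathrm{cl}(f^n)}{n},
\]
where $\mathrm{cl}(g)$ is the least number of commutators in $G$ whose product is $g$.

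The answer involves a quotient of the dynamics that was constructed by Garc\'ia-Sassi and Tal \cite{GT1,GT2}. Let $f\in G$, with a lift $\tilde f$ to the plane. A continuum $K\subseteq\R^2$ is \emph{$f$-bounded} if
\[
\sup_{j\in\Z}\diam \tilde f^j(K)<\infty .
\]
We call $f$ \emph{reduced} if the only $f$-bounded continua are points. When $f$ is hyperbolic, collapsing each maximal $f$-bounded continuum to a point yields a torus again, and $f$ induces on it a reduced map $f_*\in G$ (see Lemma \ref{lem:factor}). This map is the \emph{essential factor} of $f$. It is well defined up to conjugacy in $G$. Throughout, \emph{conjugate} means conjugate in $G$.

\begin{definition}
An element $f\in G$ is \emph{chiral} if it is hyperbolic and there is no $k\geq1$ such that $f_*^k$ is conjugate to $f_*^{-k}$. Two hyperbolic elements $f,g$ are \emph{commensurable} if $f_*^k$ is conjugate to $g_*^l$ for some non-zero integers $k,l$.
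\end{definition}

\begin{theoremalph}\label{thm:A}
An element of $G$ has positive stable commutator length if and only if it is chiral. The same criterion holds for the elements of $\Diff$, with stable commutator length computed in $\Diff$.
\end{theoremalph}

In fact we determine all the linear relations between the values of homogeneous quasi-morphisms. In the next statement, a \emph{Bestvina-Fujiwara quasi-morphism} is the homogenization of one of the counting quasi-morphisms of \cite{BF} for the action of $G$ on $\fine$.

\begin{theoremalph}\label{thm:B}
Let $f_1,\dots,f_r\in G$ be chiral and pairwise non-commensurable, and let $t_1,\dots,t_r\in\R$. Then some linear combination $\varphi$ of Bestvina-Fujiwara quasi-morphisms satisfies $\varphi(f_i)=t_i$ for all $i$. Moreover:
\begin{enumerate}[a)]
\item On any given finite subset of $G$, every homogeneous quasi-morphism coincides with a linear combination of Bestvina-Fujiwara quasi-morphisms.
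\item Let $f$ be chiral and $g\in G$. All homogeneous quasi-morphisms take the same value on $f$ and $g$ if and only if $g$ is hyperbolic and $f_*^k$ is conjugate to $g_*^k$ for some $k\geq 1$.
\end{enumerate}
\end{theoremalph}

Thus, for a chiral map, the values of quasi-morphisms recover the topological conjugacy class of a power of the essential factor. The reason is the following rigidity theorem. Two hyperbolic elements have \emph{equivalent axes} if $G$ can carry arbitrarily long pieces of the axis of one uniformly close to the axis of the other, respecting directions (see Definition \ref{def:equiv}).

\begin{theoremalph}\label{thm:C}
Two hyperbolic elements $f,g\in G$ have equivalent axes if and only if $f_*^k$ is conjugate to $g_*^l$ for some $k,l\geq1$.
\end{theoremalph}

\begin{remark}
Hyperbolic elements need not be chiral. Let $U(x,y)=(x+\sin2\pi y,y)$ and $V(x,y)=(x,y+\sin 2\pi x)$. The map $VU$ has fixed points in $\torus$ with rotation vectors $(\pm1,0)$ and $(0,\pm1)$, so it is hyperbolic. The translation by $(\frac12,\frac12)$ conjugates $U$ and $V$ to their inverses. Hence $VU$ is conjugate to its inverse, and $\scl(VU)=0$.
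\end{remark}

\subsection{Context and methods}
Let $D=[0,1]^2$. The \emph{rotation set} $\rho(\tilde f)$ is the Hausdorff limit of the sets $\tilde f^n(D)/n$ \cite{MZ}. It is compact and convex, it lies in the convex hull of the vectors $\tilde f(x)-x$, and it is unchanged when $\tilde f$ is conjugated by a lift of an element of $G$.

The model for Theorem \ref{thm:A} is the theorem of Bestvina, Bromberg and Fujiwara \cite{BBF}, which says which mapping classes have positive stable commutator length. The word \emph{chiral} is borrowed from them. For homeomorphisms, several sufficient conditions are known. Bowden, Hensel and Webb \cite{BHW2} treated the Thurston representatives of pseudo-Anosov classes of punctured surfaces that are not conjugate to their inverse. Jia and Long \cite{JL} studied maps supported in subsurfaces. The closest work to ours is that of Hensel and Le Roux \cite{HL}. They proved that the fixed points at infinity of a hyperbolic element of $G$ determine its rotation set up to scale, and they derived criteria for positive stable commutator length. Theorem \ref{thm:C} replaces the rotation set by the dynamics itself. It also shows that the scale is rational, since its conclusion implies that $k\rho(\tilde f)$ is an integer translate of $l\rho(\tilde g)$. Quasi-morphisms are examples of the continuous conjugacy invariants studied by Le Roux, Passeggi, Sambarino and Wolff \cite{LPSW}.

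In a mapping class group, statements like Theorem \ref{thm:C} come from weak proper discontinuity \cite{BF}: only finitely many elements almost fix a long piece of an axis. This fails in $G$, because every map close to the identity almost fixes such a piece. Hensel and Le Roux found a metric substitute, in which the set of these elements is shown to be bounded. Our main observation is that, for reduced maps, boundedness along a whole axis implies \emph{compactness}. Homeomorphisms that match longer and longer pieces of two axes are equicontinuous, and a limit matches the two axes entirely. The stabilizer of an axis is then a locally compact group, and we show that it is virtually cyclic.

We give proofs of the two known ingredients in the forms that we need. Lemma \ref{lem:two-curves} is a version of the metric property of \cite{HL}, and Lemma \ref{lem:factor} is the construction of \cite{GT1}. Our results concern the torus only, and they do not compute the non-zero values of $\scl$.

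\subsection{Outline}
In Section \ref{sec:qm} we bound quasi-morphisms by translation lengths. This disposes of elliptic and parabolic elements, and it reduces the smooth case to the topological one. Section \ref{sec:axes} is devoted to hyperbolic elements. In Subsection \ref{sec:proofs} we state four lemmas and deduce the three theorems from them. The remaining subsections contain the proofs of the lemmas.

\section{Quasi-morphisms and non-hyperbolic isometries of the fine curve graph}\label{sec:qm}
We write $d$ for the distance in $\fine$, and $\alpha$ for the horizontal curve through the origin. The \emph{translation length} of $f\in G$ is $|f|=\lim_n d(\alpha,f^n\alpha)/n$, and $f$ is \emph{hyperbolic} if $|f|>0$.

\begin{theorem}[\cite{BHW}; {\cite[Theorem 1.3 and Lemma 4.5]{BHMMW}}]\label{thm:graph}
The graph $\fine$ is connected and Gromov hyperbolic. Moreover:
\begin{enumerate}[a)]
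\item An element of $G$ is hyperbolic if and only if its rotation set has non-empty interior.
\item If $\gamma$ and $c$ are isotopic curves, and a lift of $c$ to $\R^2$ meets at most $H$ lifts of $\gamma$, then $d(\gamma,c)\leq H+1$.
\end{enumerate}
\end{theorem}

The group $G$ has the topology of uniform convergence. For $g\in G$ set
\[
\norm g=\diam\{\tilde g(x)-x\mid x\in\R^2\}.
\]
This number does not depend on the lift, it is continuous in $g$, and $\norm{g\inv}=\norm g$. For every bounded set $K\subseteq\R^2$ we have
\begin{equation}\label{eq:norm}
\diam\tilde g(K)\leq\diam K+\norm g,\qquad d(\alpha,g\alpha)\leq\norm g+2 .
\end{equation}
The second inequality follows from Theorem \ref{thm:graph} b).

\begin{definition}
A map $\varphi:G\to\R$ is a \emph{homogeneous quasi-morphism} if $\varphi(g^n)=n\varphi(g)$ for all $g\in G$ and $n\in\Z$, and if its \emph{defect}
\[
\Delta(\varphi)=\sup_{g,h\in G}|\varphi(gh)-\varphi(g)-\varphi(h)|
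\]
is finite.
\end{definition}

Such a map is invariant under conjugation, additive on commuting elements, and bounded by its defect on commutators. The groups $G$ and $\Diff$ are perfect \cite{Fis,Thu}. In a perfect group, Bavard duality \cite{Bav} says that $\scl(f)$ is the supremum of $|\varphi(f)|/(2\Delta(\varphi))$ over all non-zero homogeneous quasi-morphisms $\varphi$.

The arguments of this section are variations on standard ones from \cite{BIP} and \cite{BHW}. Call an element of $G$ \emph{annular} if it is the identity on a neighbourhood of some curve.

\begin{lemma}\label{lem:annular}
Every homogeneous quasi-morphism $\varphi$ vanishes on annular elements.
\end{lemma}

\begin{proof}
A homeomorphism supported in a closed disc is a commutator \cite{Fis}, and so are its powers. Hence $\varphi$ vanishes on it.

Let $g$ be annular, and let $A$ be a closed essential annulus containing its support in its interior. No non-zero power of a Dehn twist lies in $G$, so $g$ is isotopic to the identity with support in $A$. By fragmentation \cite{EK}, $g=g_1\cdots g_r$, where each $g_k$ is supported in a disc inside $A$. Given $m\geq 1$, choose $t_1,\dots,t_m\in G$ such that the annuli $t_i(A)$ are pairwise disjoint. The map $\theta(h)=\prod_i t_iht_i\inv$ is a homomorphism on the elements supported in $A$, and $\varphi(\theta(h))=m\varphi(h)$. Thus $\varphi(\theta(g_k))=0$ for every $k$, and $m|\varphi(g)|\leq r\Delta(\varphi)$. Now let $m$ tend to infinity.
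\end{proof}

\begin{lemma}\label{lem:two-annular}
Let $g\in G$. If there is a curve $\gamma$ such that $\gamma$ and $g\gamma$ are both disjoint from some curve $\beta$, then $g$ is a product of two annular elements.
\end{lemma}

\begin{proof}
Let $W$ be a thin closed annular neighbourhood of $\gamma$. Both $W$ and $g(W)$ are essential annuli in the open annulus $\torus\setminus\beta$, and $g$ preserves the orientation and the homology class of $\gamma$. By the Schoenflies theorem, $g|_W$ extends to a compactly supported homeomorphism $h$ of $\torus\setminus\beta$. After precomposing $h$ with a power of a Dehn twist supported off $W$, we have $h\in G$. Then $h$ and $h\inv g$ are annular.
\end{proof}

\begin{proposition}\label{prop:upper}
Every homogeneous quasi-morphism $\varphi$ on $G$ is continuous and satisfies
\[
|\varphi(g)|\leq4\Delta(\varphi)\,|g|\qquad\text{for all }g\in G.
\]
\end{proposition}

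\begin{proof}
If two curves touch at one point without crossing, some curve is disjoint from both. So there is a path $\alpha=c_0,c_1,\dots,c_m=g\alpha$ with $m\leq2d(\alpha,g\alpha)$, in which consecutive curves are disjoint or cross exactly once. By the classification of surfaces, each consecutive pair is the image of a pair of straight curves under a homeomorphism. Precomposing with a linear automorphism, we can take this homeomorphism in $G$. Hence for $1\leq i\leq m$ there is $u_i\in G$ such that $u_i\inv c_{i-1}$ and $u_i\inv c_i$ are straight. Put $u_0=\mathrm{Id}$ and $u_{m+1}=g$.

For $0\leq i\leq m$, the map $u_i\inv u_{i+1}$ sends the straight curve $u_{i+1}\inv c_i$ to the parallel straight curve $u_i\inv c_i$. By Lemma \ref{lem:two-annular}, it is a product of two annular elements. So $g$ is a product of $2m+2$ annular elements, and Lemma \ref{lem:annular} gives
\[
|\varphi(g)|\leq\big(4d(\alpha,g\alpha)+1\big)\Delta(\varphi).
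\]
Applying this to $g^n$ and dividing by $n$ proves the inequality.

By \eqref{eq:norm}, we have $|\varphi(h)|\leq13\Delta(\varphi)$ when $\norm h\leq1$. Given $f$ and $n\geq 1$, every $g$ close enough to $f$ satisfies $\norm{f^{-n}g^n}\leq1$. Then $n|\varphi(g)-\varphi(f)|\leq14\Delta(\varphi)$. This proves continuity.
\end{proof}

In particular $\scl(g)\leq2|g|$. So the parabolic maps of \cite{Ein} have unbounded orbits in $\fine$, but every homogeneous quasi-morphism vanishes on them.

\subsection{Smooth diffeomorphisms}
The following fact rests on the automatic continuity argument recalled in \cite{BHW}.

\begin{proposition}\label{prop:smooth}
Every homogeneous quasi-morphism $\psi$ on $\Diff$ extends to a homogeneous quasi-morphism on $G$ with the same defect. Hence a diffeomorphism has the same stable commutator length in $\Diff$ and in $G$.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:annular} and \ref{lem:two-annular} hold for diffeomorphisms and smooth curves, with the same proofs. The only change is that a diffeomorphism supported in a disc is a product of at most two commutators \cite{BIP}. If $h\in\Diff$ is uniformly close to the identity, then $\alpha$ and $h\alpha$ avoid a fixed horizontal curve, so $|\psi(h)|\leq\Delta(\psi)$.

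Given $f\in G$, choose $f_i\in\Diff$ converging uniformly to $f$. For fixed $n$ and large $i,j$, the map $f_i^{-n}f_j^n$ is close to the identity, so $n|\psi(f_i)-\psi(f_j)|\leq2\Delta(\psi)$. Thus $\psi(f_i)$ converges, and the limit depends only on $f$. Homogeneity and the bound on the defect pass to the limit. The last assertion follows from Bavard duality.
\end{proof}

\section{Axes of hyperbolic isometries and essential factors}\label{sec:axes}
We now turn to the rigidity theorem, from which Theorems \ref{thm:A} and \ref{thm:B} will follow.

\begin{theoremc}
Two hyperbolic elements $f,g\in G$ have equivalent axes if and only if $f_*^k$ is conjugate to $g_*^l$ for some $k,l\geq1$.
\end{theoremc}

Lemma \ref{lem:two-curves} turns information in the graph into bounds on $\norm\cdot$. We use it first to construct the essential factor, in Lemma \ref{lem:factor}. Lemma \ref{lem:compact} then turns these bounds into convergence. It allows us to conjugate one reduced map into the stabilizer of the axis of the other, and Lemma \ref{lem:stab} describes this stabilizer.

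\subsection{A few definitions and notations}
\subsubsection{Axes}
Let $f\in G$ be hyperbolic. The sequence $(f^j\alpha)_{j\in\Z}$ is a quasi-geodesic, which we call the \emph{axis} of $f$. Its endpoints in the Gromov boundary are denoted by $f^-$ and $f^+$. We use the Morse lemma and the local-to-global principle for quasi-geodesics freely; see \cite{CDP}. We also need two standard facts.

\begin{lemma}\label{lem:hyp}
Let $f\in G$ be hyperbolic and put $x_j=f^j\alpha$. There is an integer $C\geq3$ with the following properties.
\begin{enumerate}[a)]
\item If $u\in G$ fixes $f^-$ and $f^+$, then $d(ux_0,x_i)\leq C$ for some $i$, and $d(x_j,ux_j)\leq d(x_0,ux_0)+C$ for all $j$.
\item For all $N,A\geq 1$ there is $n$ such that every $u\in G$ which fixes a vertex, and moves $x_{-n}$ and $x_n$ by at most $A$, moves $x_0$ and $x_N$ by at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $f$ only.

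a) The quasi-geodesics $(ux_j)$ and $(x_j)$ have the same constants and the same endpoints. So they are at bounded Hausdorff distance, which gives the first claim. Fix $j$, and let $\sigma$ be a unit speed geodesic from $x_{-n}$ to $x_n$, with $n$ large. The points $x_0,x_j,ux_0,ux_j$ are at bounded distance from points $\sigma(s_0),\sigma(s_j),\sigma(s_0'),\sigma(s_j')$. The isometry $u$ preserves the direction of the axis, so $s_j'-s_0'$ and $s_j-s_0$ differ by a bounded amount. Then so do $s_j'-s_j$ and $s_0'-s_0$.

b) Let triangles be $\delta$-thin, and let $u$ fix the vertex $o$. Let $x$ be one of $x_{\pm n}$, and let $z$ be a point of a geodesic $[o,x]$ with $d(z,x)\geq A$. Thinness of the triangle $o,x,ux$ gives $d(z,uz)\leq\delta$. Each of $x_0$ and $x_N$ is at bounded distance from $[x_{-n},x_n]$, hence from a point $z$ of $[o,x_{-n}]\cup[o,x_n]$. For large $n$ this point is at distance at least $A$ from $x_{-n}$ and $x_n$. So $u$ moves $x_0$ and $x_N$ by a bounded amount.
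\end{proof}

\subsubsection{Equivalent axes}
The following relation is due to Bestvina and Fujiwara \cite{BF}.

\begin{definition}\label{def:equiv}
Two hyperbolic elements $f,g\in G$ have \emph{equivalent axes}, written $f\sim g$, if there is $B\geq1$ with the following property. For every large $n$ there are $u_n\in G$ and integers $i_n(j)$, for $|j|\leq n$, such that $i_n(n)>i_n(-n)$ and
\[
d\big(u_nf^j\alpha,\ g^{i_n(j)}\alpha\big)\leq B\qquad\text{for }|j|\leq n.
\]
\end{definition}

This is an equivalence relation. A hyperbolic element is equivalent to its conjugates and to its positive powers.

\begin{theorem}[{\cite[Proposition 5 and its proof]{BF}}; see also {\cite[Section 2]{BHW2}}]\label{thm:BF}
Let $f,g_1,\dots,g_r\in G$ be hyperbolic. Suppose that $f\not\sim f\inv$, and that $f\not\sim g_i$ and $f\not\sim g_i\inv$ for all $i$. Then there is a Bestvina-Fujiwara quasi-morphism $\varphi$ with $\varphi(f)\neq0$ and $\varphi(g_i)=0$ for all $i$.
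\end{theorem}

\subsection{The Bestvina-Fujiwara method and the proofs}\label{sec:proofs}
To apply Theorem \ref{thm:BF} we have to understand the relation $\sim$. The four lemmas below are proved in the next subsections.

\begin{lemma}\label{lem:two-curves}
Let $R\geq1$ be an integer, and let $a,b,a',b'$ be curves with $d(a,b)\geq3R+11$. Then $\norm u$ is bounded on the set
\[
\{u\in G\mid d(ua,a')\leq R\text{ and }d(ub,b')\leq R\}.
\]
\end{lemma}

\begin{lemma}\label{lem:factor}
Let $f\in G$ be hyperbolic. There are a uniform limit $\pi:\torus\to\torus$ of elements of $G$ and a map $f_*\in G$ such that $\pi f=f_*\pi$ and the fibres of a lift of $\pi$ are the maximal $f$-bounded continua. The map $f_*$ is unique up to conjugacy. It is reduced and hyperbolic, it has the same rotation set as $f$, it is a limit of conjugates of $f$, and $f_*\sim f$.
\end{lemma}

\begin{lemma}\label{lem:compact}
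Let $f,g\in G$ be reduced, let $M>0$, and let $i:\Z\to\Z$ be a quasi-isometry with $i(0)=0$. Let $(u_n)$ be a sequence in $G$ such that, for every $j\in\Z$,
\[
\norm{g^{-i(j)}u_nf^j}\leq M\qquad\text{for all large }n.
\]
Then $(u_n)$ has a subsequence that converges in $G$.
\end{lemma}

\begin{lemma}\label{lem:stab}
Let $g\in G$ be reduced and hyperbolic. Then $\langle g\rangle$ has finite index in the group of elements of $G$ that fix both $g^-$ and $g^+$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma \ref{lem:factor} we have $f\sim f_*$ and $g\sim g_*$. So we may assume that $f$ and $g$ are reduced. If $f^k$ is conjugate to $g^l$ with $k,l\geq1$, then $f\sim g$.

Conversely, suppose that $f\sim g$. Take $B$, $u_n$ and $i_n$ as in Definition \ref{def:equiv}, with $B$ an integer. Replacing $u_n$ by $g^{-i_n(0)}u_n$, we may assume that $i_n(0)=0$. Both axes are quasi-geodesics and the $u_n$ are isometries, so the maps $i_n$ are quasi-isometric embeddings with constants independent of $n$. After a diagonal extraction, for each $j$ the integer $i_n(j)$ is equal to some $i(j)$ for all large $n$. The map $i:\Z\to\Z$ is a quasi-isometry, and $i(j)\to\pm\infty$ as $j\to\pm\infty$.

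Choose $N$ with $d(\alpha,f^N\alpha)\geq3B+11$. For fixed $j$ and large $n$, the element $v=g^{-i(j)}u_nf^j$ satisfies
\[
d(v\alpha,\alpha)\leq B,\qquad d\big(vf^N\alpha,\ g^{i(j+N)-i(j)}\alpha\big)\leq B .
\]
As $j$ varies, the exponent $i(j+N)-i(j)$ takes only finitely many values. So Lemma \ref{lem:two-curves} provides a single constant $M$ such that, for every $j$, we have $\norm{g^{-i(j)}u_nf^j}\leq M$ for all large $n$.

By Lemma \ref{lem:compact}, a subsequence of $(u_n)$ converges to some $u\in G$. Then $\norm{g^{-i(j)}uf^j}\leq M$ for all $j$, and \eqref{eq:norm} gives
\[
d\big(uf^j\alpha,\ g^{i(j)}\alpha\big)\leq M+2\qquad\text{for all }j\in\Z.
\]
Hence $u(f^\pm)=g^\pm$, and $ufu\inv$ fixes $g^-$ and $g^+$. By Lemma \ref{lem:stab}, there are $k\geq1$ and $l\in\Z$ with $uf^ku\inv=g^l$. The left-hand side is hyperbolic with attracting point $g^+$, so $l\geq1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
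Let $\psi$ be any homogeneous quasi-morphism on $G$. By Proposition \ref{prop:upper}, it vanishes on non-hyperbolic elements, and it is continuous. If $f$ is hyperbolic, then $f_*$ is a limit of conjugates of $f$, so $\psi(f)=\psi(f_*)$. It follows that
\begin{equation}\label{eq:relations}
k\psi(f)=l\psi(g)\quad\text{whenever $f,g$ are hyperbolic and $f_*^k$ is conjugate to $g_*^l$.}
\end{equation}
In particular $\psi$ vanishes on every element that is not chiral.

Let $f_1,\dots,f_r$ be chiral and pairwise non-commensurable, with essential factors $e_1,\dots,e_r$. These maps and their inverses are their own essential factors. By Theorem \ref{thm:C}, for $i\neq j$ the map $e_i$ is equivalent neither to $e_j$ nor to $e_j\inv$. If we had $e_i\sim e_i\inv$, then $e_i^k$ would be conjugate to $e_i^{-l}$ for some $k,l\geq1$. Comparing translation lengths gives $k=l$, which contradicts chirality. So Theorem \ref{thm:BF} provides Bestvina-Fujiwara quasi-morphisms $\varphi_1,\dots,\varphi_r$ such that $\varphi_i(f_j)=\varphi_i(e_j)$ is non-zero exactly when $i=j$. A linear combination of them takes any prescribed values on the $f_i$. This is the first assertion of Theorem \ref{thm:B}.

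Taking $r=1$, we see that some homogeneous quasi-morphism is non-zero on $f$ if and only if $f$ is chiral. Together with Bavard duality and Proposition \ref{prop:smooth}, this proves Theorem \ref{thm:A}.

For Theorem \ref{thm:B} a), let $\psi$ and a finite set $\Sigma\subseteq G$ be given. Choose representatives $f_1,\dots,f_r$ of the commensurability classes of chiral elements of $\Sigma$. Take a linear combination $\varphi$ of Bestvina-Fujiwara quasi-morphisms with $\varphi(f_i)=\psi(f_i)$. Then $\varphi=\psi$ on the chiral elements of $\Sigma$ by \eqref{eq:relations}, and both vanish on the others.

For b), the condition is sufficient by \eqref{eq:relations}. Suppose that $f$ is chiral and that no homogeneous quasi-morphism distinguishes $f$ from $g$. Then $g$ is chiral by Theorem \ref{thm:A}, and it is commensurable with $f$ by the first assertion. So $f_*^k$ is conjugate to $g_*^l$ for some $k\geq1$ and $l\neq0$. Applying \eqref{eq:relations} to a quasi-morphism that is non-zero on $f$ gives $k=l$.
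\end{proof}

\subsection{Proof of Lemma \ref{lem:two-curves}}
The idea is that if a long curve is at bounded distance from a short one, then it spirals around some short curve $\gamma$. This spiral is passed on to every neighbour that is far from $\gamma$.

The \emph{size} of a curve is the supremum of the diameters of the lifts to $\R^2$ of its simple subarcs. The size of a curve with homology class $w\in\Z^2$ is at least $|w|$. So curves of bounded size lie in finitely many homology classes.

Let $(\gamma_n)$ be a sequence of curves of bounded size, all in the same class $w$, and let $\A=\R^2/\Z w$. The preimage of $\gamma_n$ in $\A$ consists of disjoint circles $\gamma_n^k$, indexed in order by $k\in\Z$. For $H\geq1$, an \emph{$H$-band} is a closed annulus in $\A$ bounded by $\gamma_n^k$ and $\gamma_n^{k+H}$. For given $n$ and $H$, the deck group permutes the $H$-bands transitively. An $H$-band covers each point of $\torus$ at most $H+1$ times.

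\begin{definition}
A curve $c_n$ \emph{crosses $H$-bands} if its preimage in $\A$ contains an arc that lies in an $H$-band and joins the two boundary circles. A sequence of curves $(c_n)$ is \emph{$H$-spiralling} if the preimage of $c_n$ in $\A$ contains a simple arc $\sigma_n$ lying in an $H$-band, and the diameters of the lifts of the $\sigma_n$ to $\R^2$ tend to infinity.
\end{definition}

An $H$-spiralling sequence is also $(H+1)$-spiralling. Suppose that $c_n$ does not cross $H$-bands. Then it is isotopic to $\gamma_n$, and each of its lifts meets at most $H$ of the circles $\gamma_n^k$. By Theorem \ref{thm:graph} b), we obtain
\begin{equation}\label{eq:no-cross}
d(c_n,\gamma_n)\leq H+1,\quad\text{and $c_n$ lifts to a closed curve in an $(H+1)$-band.}
\end{equation}

\begin{lemma}\label{lem:transfer}
Suppose that $(c_n)$ is $H$-spiralling, that every $c_n'$ crosses $H$-bands, and that the cardinality of $c_n\cap c_n'$ is bounded. Then $(c_n')$ is $H$-spiralling.
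\end{lemma}

\begin{proof}
Let $\sigma_n$ be as in the definition, lying in a band $B_n$. Let $\tau_n\subseteq B_n$ be a simple arc in the preimage of $c_n'$ that joins the two boundary circles. Choose lifts $\tilde\sigma_n$ and $\tilde\tau_n$ in the strip $\tilde B_n\subseteq\R^2$. Suppose that $\diam\tilde\tau_n$ is bounded along a subsequence.

Let $p$ be the coordinate in the direction of $w$. The strips $\tilde B_n$ have bounded width, so the length of $p(\tilde\sigma_n)$ tends to infinity. There is a constant $E$, independent of $n$, such that every $z\in\tilde B_n$ can be joined to one end of the strip inside $\tilde B_n\cap\{p\leq p(z)+E\}$, and to the other end inside $\tilde B_n\cap\{p\geq p(z)-E\}$. Indeed, one can move perpendicularly to $w$ until the boundary is reached, and then follow a lift of $\gamma_n$, which has bounded size.

The arc $\tilde\tau_n$ separates the two ends of the strip. It therefore meets every translate $\tilde\sigma_n+kw$ whose image under $p$ extends by more than $E$ beyond $p(\tilde\tau_n)$ on both sides. Along our subsequence, the number of these translates tends to infinity. Since $\sigma_n$ and $\tau_n$ are simple arcs in $\A$, different values of $k$ give different points of $\sigma_n\cap\tau_n$. But this set has at most $(H+1)\,\#(c_n\cap c_n')$ points, a contradiction. So $\diam\tilde\tau_n\to\infty$.
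\end{proof}

\begin{lemma}\label{lem:size}
Let $R\geq1$ be an integer and let $a,b,a',b'$ be curves. Suppose that $a\cap b$ is finite and $d(a,b)\geq3R+2$. Then $\size(ua)$ is bounded over all $u\in G$ with $d(ua,a')\leq R$ and $d(ub,b')\leq R$.
\end{lemma}

\begin{proof}
Suppose that $\size(u_na)\to\infty$ for a sequence of such elements. We pass to subsequences without further mention. Choose curves
\[
a'=c_n^0,\ c_n^1,\ \dots,\ c_n^R=u_na
\]
such that consecutive ones are equal or adjacent. We may assume that for each $j$ the size of $c_n^j$ is bounded or tends to infinity. Let $i<R$ be the last index for which it is bounded. Put $\gamma_n=c_n^i$, and assume that these curves have the same homology class. Bands are taken with respect to $\gamma_n$.

We claim that $(c_n^j)_n$ is $(j-i)$-spiralling for $i<j\leq R$. For large $n$, the curve $c_n^{i+1}$ meets $\gamma_n$ at most once. So each of its simple subarcs is the union of at most two arcs that lift into $1$-bands. As its size tends to infinity, the claim holds for $j=i+1$. Assume the claim for some $j<R$, and put $H=j-i$. We may assume that the same one of the following cases occurs for all $n$.
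\begin{itemize}
\item If $c_n^{j+1}=c_n^j$, there is nothing to prove.
\item If $c_n^{j+1}$ is adjacent to $c_n^j$ and crosses $H$-bands, Lemma \ref{lem:transfer} applies.
\item If $c_n^{j+1}$ does not cross $H$-bands, it lifts into an $(H+1)$-band by \eqref{eq:no-cross}. Its size tends to infinity, so it is $(H+1)$-spiralling.
\end{itemize}
This proves the claim. In particular $(u_na)$ is $R$-spiralling.

We have $d(\gamma_n,u_na)\leq R$ and $d(u_na,u_nb)\geq3R+2$. So every curve within distance $R$ of $u_nb$ is at distance at least $R+2$ from $\gamma_n$. By \eqref{eq:no-cross}, every such curve crosses $R$-bands. The cardinality of $u_na\cap u_nb$ is constant, so $(u_nb)$ is $R$-spiralling by Lemma \ref{lem:transfer}. Now apply Lemma \ref{lem:transfer} along paths of length at most $R$ from $u_nb$ to $b'$. We find that the constant sequence $(b')$ is $R$-spiralling.

This is impossible. If $b'$ is isotopic to $\gamma_n$, then every simple arc in its preimage in $\A$ projects to a simple arc of $b'$. If it is not, then each period of $b'$ shifts the circles $\gamma_n^k$ by a non-zero amount, so an arc in an $R$-band covers at most $R+1$ periods. In both cases the lifts of these arcs have diameter at most $(R+1)\size(b')$.
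\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two-curves}]
Choose polygonal curves $a_1,a_2,b_1$ in general position such that $a_1$ is disjoint from $a$, the curve $a_2$ crosses $a_1$ exactly once, and $b_1$ is disjoint from $b$. For $k=1,2$ and every $u$ in the given set, we have
\[
d(ua_k,a')\leq R+2,\qquad d(ub_1,b')\leq R+2,\qquad d(a_k,b_1)\geq3(R+2)+2 .
\]
By Lemma \ref{lem:size}, the sizes of $ua_1$ and $ua_2$ are bounded. The lifts of $a_1$ and $a_2$ cut out a fundamental domain $D'$ with four sides. The images of these sides under $\tilde u$ have bounded diameter, and hence so does $\tilde u(D')$. Finally, $\norm u\leq\diam\tilde u(D')+\diam D'$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:factor}}
Fix a hyperbolic $f\in G$ and put $x_j=f^j\alpha$. The main point is that $f$-bounded continua are uniformly bounded.

\begin{lemma}\label{lem:injective}
An $f$-bounded continuum $K$ is disjoint from $K+m$ for every non-zero $m\in\Z^2$.
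\end{lemma}

\begin{proof}
Otherwise the closed set $Z=\bigcup_{k\in\Z}(K+km)$ is connected. Let $\xi$ be a non-zero linear form with $\xi(m)=0$. The set $Z$ separates the half-planes where $\xi$ is very large and very negative, and so does each $\tilde f^j(Z)$. Choose $m'\in\Z^2$ with $\xi(m')$ so large that $D$ lies above $Z-m'$ and below $Z+m'$. Each $\tilde f^j$ is at bounded distance from the identity, so $\tilde f^j(D)$ lies above $\tilde f^j(Z)-m'$ and below $\tilde f^j(Z)+m'$. Therefore
\[
\diam\xi(\tilde f^j(D))\leq\diam\xi(\tilde f^j(K))+2\xi(m'),
\]
which is bounded. Then $\rho(\tilde f)$ lies in a line, contradicting Theorem \ref{thm:graph} a).
\end{proof}

\begin{lemma}\label{lem:uniform}
There is $M>0$ such that every $f$-bounded continuum has diameter at most $M$.
\end{lemma}

\begin{proof}
Let $C$ be given by Lemma \ref{lem:hyp}, and choose $N$ with $d(x_0,x_N)\geq3C+11$. By Lemma \ref{lem:two-curves}, there is $M$ such that $\norm h\leq M$ whenever $h\in G$ moves $x_0$ and $x_N$ by at most $C$.

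Let $K$ be $f$-bounded, and put $A=2\sup_j\diam\tilde f^j(K)+4$. Let $n$ be given by Lemma \ref{lem:hyp} b) for $N$ and $A$. Take a small compact connected polygonal neighbourhood of $K$ that is disjoint from its integer translates, which exists by Lemma \ref{lem:injective}. Filling its holes gives a closed disc $P$. It is still disjoint from its translates, because the boundaries are disjoint and a compact set cannot contain a non-trivial translate of itself. Filling holes does not change the diameters of the iterates. So if the neighbourhood is small enough, then $\diam\tilde f^j(P)\leq A/2-1$ for $|j|\leq n$.

Given $y,z\in K$, choose a homeomorphism supported in $P$ that sends $y$ to $z$. It induces an element $h\in G$ with $\norm h\geq|y-z|$. For $|j|\leq n$ we have $\norm{f^{-j}hf^j}\leq A-2$, so $d(x_j,hx_j)\leq A$ by \eqref{eq:norm}. As $h$ is supported in a disc of $\torus$, it fixes some curve. By Lemma \ref{lem:hyp} b), it moves $x_0$ and $x_N$ by at most $C$. Hence $|y-z|\leq\norm h\leq M$.
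\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:factor}]
The iterates of an $f$-bounded continuum are $f$-bounded, so they all have diameter at most $M$. The union of two intersecting $f$-bounded continua is $f$-bounded. Hence, for $x\in\R^2$, the closure $[x]$ of the union of all $f$-bounded continua containing $x$ is itself $f$-bounded. The sets $[x]$ are the maximal $f$-bounded continua. They form a partition of the plane that is invariant under $\tilde f$ and $\Z^2$. By the uniform bound, a Hausdorff limit of $f$-bounded continua is $f$-bounded, so this partition is upper semicontinuous. By maximality, $[x]$ has no bounded complementary component. By Lemma \ref{lem:injective}, it projects injectively to $\torus$.

We thus have an upper semicontinuous partition of $\torus$ into continua, each of which is a nested intersection of discs. Moore's theorem for surfaces \cite[Section 25]{Dav} says that the quotient map of such a partition is a uniform limit of homeomorphisms. So we can identify the quotient with $\torus$ in such a way that the quotient map $\pi$ is a limit of elements $h_n\in G$. Let $f_*$ be the homeomorphism induced by $f$. Two such identifications differ by an element of $G$, so $f_*$ is unique up to conjugacy. The uniform distance between $h_nf$ and $f_*h_n$ tends to zero, so $h_nfh_n\inv\to f_*$. In particular $f_*\in G$.

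A lift $\tilde\pi$ is at bounded distance from the identity, its fibres are the sets $[x]$, and $\tilde\pi\tilde f=\tilde f_*\tilde\pi$ for a suitable lift of $f_*$. Hence $\rho(\tilde f_*)=\rho(\tilde f)$, and $f_*$ is hyperbolic. The preimage under $\tilde\pi$ of an $f_*$-bounded continuum is an $f$-bounded continuum, so it lies in one fibre. Thus $f_*$ is reduced.

It remains to see that $f_*\sim f$. Put $\beta_n=h_n\inv\alpha$. Given $k$, for large $n$ we have $\norm{f_*^{-j}h_nf^jh_n\inv}\leq1$ whenever $|j|\leq k$. By \eqref{eq:norm},
\[
d\big(f^j\beta_n,\ h_n\inv f_*^j\alpha\big)\leq3\qquad\text{for }|j|\leq k.
\]
So every piece of length $2k$ of the orbit $(f^j\beta_n)_j$ is a quasi-geodesic, with constants independent of $k$ and $n$. For large $k$, the local-to-global principle shows that the whole orbit is a quasi-geodesic with uniform constants. Its endpoints are $f^-$ and $f^+$, so it is uniformly close to the axis of $f$. Hence $h_n\inv$ carries the piece $(f_*^j\alpha)_{|j|\leq k}$ uniformly close to the axis of $f$, respecting directions.
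\end{proof}

\subsection{Proofs of Lemmas \ref{lem:compact} and \ref{lem:stab}, and a further consequence}
\begin{proof}[Proof of Lemma \ref{lem:compact}]
Suppose that $(u_n)$ is not equicontinuous. After passing to a subsequence, there are $\varepsilon>0$ and segments $K_n\subseteq\R^2$ with $\diam K_n\to0$ and $\diam\tilde u_n(K_n)\geq\varepsilon$. The latter diameters are bounded, since $\norm{u_n}\leq M$ for large $n$. After integer translations and a further extraction, the sets $\tilde u_n(K_n)$ converge to a continuum $K$ with $\diam K\geq\varepsilon$.

Fix $j$, and write $g^{-i(j)}u_n=(g^{-i(j)}u_nf^j)f^{-j}$. By \eqref{eq:norm}, for large $n$,
\[
\diam\tilde g^{-i(j)}\big(\tilde u_n(K_n)\big)\leq M+\diam\tilde f^{-j}(K_n).
\]
The last term tends to zero, because $\tilde f^{-j}$ is uniformly continuous. So $\diam\tilde g^{-i(j)}(K)\leq M$ for every $j$. Every integer is at bounded distance from some $-i(j)$, so $K$ is $g$-bounded. This contradicts the assumption that $g$ is reduced.

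We also have $\norm{f^{-j}u_n\inv g^{i(j)}}\leq M$ for large $n$. So the same argument shows that $(u_n\inv)$ is equicontinuous, this time because $f$ is reduced. By the Arzel\`a-Ascoli theorem, a subsequence of $(u_n)$ converges to a homeomorphism. The limit is homotopic to the identity, so it belongs to $G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
Let $\Gamma$ be the group of elements of $G$ that fix $g^-$ and $g^+$, with the induced topology. Put $y_j=g^j\alpha$, let $C\geq3$ be given by Lemma \ref{lem:hyp} for $g$, and set
\[
\Gamma_C=\{u\in\Gamma\mid d(\alpha,u\alpha)\leq C\}.
\]
By Lemma \ref{lem:hyp} a), we have $\Gamma=\bigcup_ig^i\Gamma_C$, and each $u\in\Gamma_C$ moves every $y_j$ by at most $2C$. Choose $N$ with $d(y_0,y_N)\geq6C+11$. For $u\in\Gamma_C$, every conjugate $g^{-j}ug^j$ moves $y_0$ and $y_N$ by at most $2C$. By Lemma \ref{lem:two-curves}, there is $M$ such that $\Gamma_C$ is contained in
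\[
Q=\{u\in G\mid\norm{g^{-j}ug^j}\leq M\text{ for all }j\in\Z\}.
\]

The set $Q$ is closed, and it is compact by Lemma \ref{lem:compact}. By \eqref{eq:norm}, its elements move all the $y_j$ by at most $M+2$, so $Q\subseteq\Gamma$. Again by \eqref{eq:norm}, every $u\in\Gamma$ with $\norm u\leq1$ belongs to $\Gamma_C$. So $Q$ is a compact neighbourhood of the identity in $\Gamma$. A locally compact group that acts continuously and faithfully on a connected surface is a Lie group \cite{MoZ}. Hence $\Gamma$ is a Lie group.

Suppose that $\Gamma$ is not discrete. Then it contains a non-trivial one-parameter subgroup $(u_t)$, which lifts to a flow $(\tilde u_t)$ of the plane. Choose $\varepsilon>0$ such that, for $|t|\leq\varepsilon$, we have $u_t\in Q$ and $\tilde u_t$ moves every point by at most $1$. The conjugate $\tilde g^j\tilde u_t\tilde g^{-j}$ has the same rotation set as $\tilde u_t$, and this set lies in the closed unit disc. The displacement vectors of this conjugate form a set of diameter at most $M$, whose convex hull contains the rotation set. So the conjugate moves every point by at most $M+1$.

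Let $x$ be a point that is not fixed by the flow, and let $K=\{\tilde u_t(x)\mid|t|\leq\varepsilon\}$. For every $j$, the set $\tilde g^j(K)$ lies in the ball of radius $M+1$ about $\tilde g^j(x)$. So $K$ is a $g$-bounded continuum that is not a point, a contradiction.

Thus $\Gamma$ is discrete and $Q$ is finite. Since $\Gamma=\bigcup_ig^iQ$, the subgroup $\langle g\rangle$ has finite index.
\end{proof}

The same compactness restores weak proper discontinuity in discrete subgroups.

\begin{corollary}
A discrete subgroup $\Lambda$ of $G$ that contains a reduced hyperbolic element $g$ is virtually cyclic or acylindrically hyperbolic.
\end{corollary}

\begin{proof}
Put $y_j=g^j\alpha$. By Osin's criterion \cite[Theorem 1.2]{Osi}, it suffices to show that for every $R$ there is $n$ such that only finitely many elements of $\Lambda$ move both $y_{-n}$ and $y_n$ by at most $R$. If this fails for some $R$, we can choose such elements $u_n\in\Lambda$, one for each $n$, that are pairwise distinct. By thinness of quadrilaterals and the Morse lemma, $u_n$ moves every $y_j$ with $|j|\leq n$ by at most a constant independent of $n$. By Lemma \ref{lem:two-curves}, there is $M$ such that, for every $j$, we have $\norm{g^{-j}u_ng^j}\leq M$ for all large $n$. By Lemma \ref{lem:compact}, a subsequence $(u_{n_k})$ converges. Then the non-trivial elements $u_{n_k}\inv u_{n_{k+1}}$ of $\Lambda$ tend to the identity, which contradicts discreteness.
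\end{proof}

\end{document}
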